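\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{rem}{Remark}
\newtheorem{quest}{Question}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Toric $g$-Vectors, Cycles in the Boundary\\
and Approximation of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a topological lower bound for the toric $g$-numbers of an arbitrary
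convex polytope. Let $P$ have dimension $d$ and let $1\leqslant k\leqslant d/2$.
If a subcomplex of $\partial P$ carries $b$ cycles of dimension $k-1$ that stay
homologically independent in its $k$-th star neighbourhood, then
$g_k(P)\geqslant\binom{d+1}{k}b$. As a corollary we obtain Kalai's geometric
lower bound for all polytopes: if $P_n$ converge to a smooth convex body, then
$g_k(P_n)\to\infty$ for every $1\leqslant k\leqslant d/2$. For simplicial
polytopes this is a theorem of Adiprasito, Nevo and Samper. We also find the
rate. Every polytope within Hausdorff distance $\eps$ of a body of positive
affine surface area has $g_k\geqslant c\,\eps^{-(d-1)/2}$, and the exponent is
best possible. No rationality is assumed. The main tool is a resolution of the
intersection cohomology sheaf by sheaves supported on the stars of faces.
\end{abstract}

\section{Introduction}
The linear equations satisfied by the flag numbers of convex polytopes were
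found by M.~Bayer and L.~Billera \cite{BB}. V.~Buchstaber and N.~Erokhovets
\cite{BE} express them as functional equations for a quasi-symmetric function,
and end by asking which solutions come from a single polytope. Among the
restrictions they list, the deepest is the nonnegativity of the toric
$g$-numbers
$$
g_k(P)\geqslant 0,\qquad 1\leqslant k\leqslant d/2,\quad d=\dim P,
$$
proved by R.~Stanley \cite{St2} for rational polytopes and by K.~Karu \cite{Karu}
in general. Our subject is the next question: what does it mean for the polytope
that one of these inequalities is tight, or nearly tight?

For simplicial polytopes this is well understood. The equality $g_k=0$
characterizes $(k-1)$-stacked polytopes \cite{MN}. G.~Kalai \cite{K2} conjectured
that $g_k$ tends to infinity along any sequence of simplicial polytopes
converging to a smooth convex body. This was proved by K.~Adiprasito, E.~Nevo and
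J.~Samper \cite{ANS}, who also found the order of growth for bodies of class
$C^2$. They show that $g_k$ bounds a Betti number of every induced subcomplex.
A second part of Kalai's conjecture, which concerns the Macaulay inequalities, is
the subject of the recent paper \cite{H}.

These arguments take place in the Stanley--Reisner ring. For a general polytope
$g_k$ is the dimension of an intersection cohomology group. There is no ring
structure, and the bound for induced subcomplexes is false (see Section 2).
Triangulating the boundary does not help, since it can increase $g_k$ by an
arbitrary amount. The number $g_2$ still counts the stresses of a framework
\cite{W,K1}, so rigidity theory applies to it, and we claim nothing essentially
new for $k\leqslant 2$. For $k\geqslant 3$ there are lower bounds in terms of a
face and its face figure \cite{BM}, but we know of no earlier bound in terms of
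the topology of subcomplexes or the distance to a smooth body.

For a subcomplex $\Delta\subset\partial P$ let $\St\Delta$ be the union of the
proper faces of $P$ that meet $\Delta$. Our main result is that for every
$d$-polytope and $1\leqslant k\leqslant d/2$
$$
g_k(P)\geqslant\binom{d+1}{k}\,
\rk\Bigl(\widetilde H_{k-1}(\Delta;\R)\to\widetilde H_{k-1}(\St^k\Delta;\R)\Bigr).
$$
It implies that $g_k(P_n)\to\infty$ whenever polytopes $P_n$ converge to a body
$K$ that is smooth, or strictly convex, or has one point of positive curvature.
If the curvature of $K$ is positive on a set of positive measure, then
$$
g_k(P)\geqslant c(K)\,\dist(P,K)^{-(d-1)/2}
$$
for all polytopes $P$ close to $K$. Here and below $\dist$ is the Hausdorff
distance.

The proof combines two known ideas. The first is the partition complex of a
simplicial complex \cite{AY}. It explains why a Betti number appears in a face
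ring with a binomial multiplicity, as in the theorem of I.~Novik and E.~Swartz
\cite{NS}. The second is the use of complexes of pure sheaves on a fan, due to
T.~Braden and V.~Lunts \cite{BrL,Br}. The new step is to use such a complex as a
partition complex for a general polytope. It turns the hard Lefschetz theorem
for the face figures into a vanishing statement near an arbitrary subcomplex.

The sections are arranged as follows.

Sections 2 and 3 fix the notation and state the facts about intersection
cohomology of polytopes that we use.

In Section 4 we construct the resolution. Apart from the facts of Section 3 the
construction is self-contained.

In Section 5 the main inequality is proved.

Section 6 produces cycles from maps of $\partial P$ to a round sphere. This gives
an explicit bound for polytopes close to a ball.

In Section 7 we treat general convex bodies and show that the exponent
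$(d-1)/2$ is sharp.

Section 8 says what remains open.

\section{Toric $g$-Vector and Star Neighbourhoods}
Throughout, $P\subset\R^d$ is a convex polytope of dimension $d\geqslant 2$. Its
faces include $\varnothing$ and $P$. The {\itshape rank} of a face is
$r(F)=\dim F+1$. For faces $F\subset G$ we write $G/F$ for the face figure, a
polytope of dimension $r(G)-r(F)-1$. Homology and cohomology have real
coefficients.

\begin{defin}[\cite{St2}]
Set $g(\varnothing,t)=1$. For a polytope $Q$ of dimension $n\geqslant 0$ put
$$
\sum_{i=0}^n h_it^i=\sum_{F\subsetneq Q}g(F,t)(t-1)^{n-r(F)},\qquad
g(Q,t)=\sum_{0\leqslant i\leqslant n/2}(h_i-h_{i-1})t^i,
$$
where $h_{-1}=0$. The coefficients $g_i(Q)$ of $g(Q,t)$ are the {\itshape toric
$g$-numbers}.
\end{defin}

For fixed $d$ and $k$ the number $g_k(P)$ is a fixed linear combination of the
flag numbers of $P$. For example,
$$
g_1=f_0-d-1,\qquad g_2=f_1+f_{02}-3f_2-df_0+\binom{d+1}{2}.
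$$

\begin{defin}
A {\itshape subcomplex} $\Delta$ is a set of faces different from $P$ that
contains $\varnothing$ and is closed under taking subfaces. We use the same
letter for the union of these faces. The {\itshape star neighbourhood}
$\St\Delta$ is the smallest subcomplex containing all faces $G\ne P$ that have a
vertex in $\Delta$. Its iterates are denoted by $\St^j\Delta$. We set
$$
b_k(\Delta)=\rk\Bigl(\widetilde H_{k-1}(\Delta)\to
\widetilde H_{k-1}(\St^k\Delta)\Bigr).
$$
\end{defin}

\begin{example}
Some thickening of $\Delta$ is necessary. Let $P$ be a pyramid over a simplicial
$3$-polytope $Q$. Then $g_2(P)=0$, while the subcomplexes induced on sets of
vertices of $Q$ can have an arbitrarily large first Betti number. For simplicial
$4$-polytopes this is impossible by \cite{ANS}.
\end{example}

\section{Pure Sheaves}
We follow \cite{BBFK,BL}; see also the survey \cite{Br}.

Let $V=\R^{d+1}$. For a face $F$ let $A_F$ be the ring of polynomial functions on
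the linear span of $F\times\{1\}\subset V$. It has $r(F)$ variables, each of
degree $1$, and it is a quotient of $A=A_P$. In particular $A_\varnothing=\R$.
All modules are finitely generated and graded by nonnegative integers, and all
maps preserve the degree. We write $M\langle m\rangle$ for $M$ with the degrees
raised by $m$, and $\Tor_j(M)$ for $\Tor_j^A(M,\R)$.

\begin{defin}
A {\itshape sheaf} $\cM$ on a subcomplex, or on the set of all faces of $P$,
consists of $A_F$-modules $\cM(F)$ and compatible $A$-linear restriction maps
$\cM(G)\to\cM(F)$ for $F\subset G$. The module of {\itshape sections} over a
subcomplex $\Delta$ is $\cM(\Delta)=\varprojlim_{F\in\Delta}\cM(F)$. Let
$\partial F$ be the set of faces strictly contained in $F$, so that
$\cM(\partial\varnothing)=0$, and put
$$
\cM(F,\partial F)=\Ker\bigl(\cM(F)\to\cM(\partial F)\bigr).
$$
The sheaf is {\itshape pure} if for every $F$ the module $\cM(F)$ is free over
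$A_F$ and maps onto $\cM(\partial F)$.
\end{defin}

Adding faces one at a time, we see that for a pure sheaf the restriction of
sections to a smaller subcomplex is always surjective.

The following theorem is the only deep input. Parts 1 and 2 are proved in
\cite{BBFK,BL}. Part 3 follows from these papers together with Karu's hard
Lefschetz theorem \cite{Karu}.

\begin{thm*}
\begin{enumerate}
\item For every face $F$ there is a pure sheaf $\cL^F$, unique up to isomorphism,
such that $\cL^F(F)=A_F$, $\cL^F(G)=0$ unless $G\supset F$, and
$\cL^F(G)\to\cL^F(\partial G)$ is a minimal free cover over $A_G$ for all
$G\supsetneq F$.
\item Every pure sheaf on a subcomplex $\Delta$ is a finite direct sum of
restrictions of sheaves $\cL^F\langle m\rangle$ with $F\in\Delta$.
\item Let $F\subsetneq G$ and $s=r(G)-r(F)$. The free module $\cL^F(G)$ has
$g_i(G/F)$ generators of degree $i$ for $i<s/2$, and no others. The module
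$\cL^F(G,\partial G)$ is free over $A_G$ and vanishes in degrees $\leqslant s/2$.
\end{enumerate}
\end{thm*}

We write $\cL=\cL^\varnothing$. For a simplicial subcomplex $\Delta$ the module
$\cL(\Delta)$ is its Stanley--Reisner ring.

\begin{cor}\label{tor}
\begin{enumerate}
\item For $F\ne P$ we have $\Tor_j(\cL^F(\partial P))=0$ if $j\geqslant 2$, and
$\Tor_1(\cL^F(\partial P))$ vanishes in degrees $\leqslant(d+1-r(F))/2$.
\item For every subcomplex $\Delta$ and $k\leqslant d/2$ we have
$\dim\Tor_0(\cL(\Delta))_k\leqslant g_k(P)$.
\end{enumerate}
\end{cor}
\begin{proof}
The sequence $0\to\cL^F(P,\partial P)\to\cL^F(P)\to\cL^F(\partial P)\to 0$ is a
free resolution over $A$. This gives the first statement. The second holds
because $\cL(P)$ maps onto $\cL(\Delta)$.
\end{proof}

\section{The Resolution}
\begin{defin}
A {\itshape resolution} on a subcomplex $\Delta$ is a finite complex
$\cM^0\to\cM^1\to\cdots$ of pure sheaves on $\Delta$ such that
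\begin{enumerate}
\item $\cM^0=\cL$, and $\cM^j(\varnothing)=0$ for $j\geqslant 1$;
\item the sequence $0\to\cM^0(F)\to\cM^1(F)\to\cdots$ is exact for every nonempty
$F\in\Delta$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{coh}
For any resolution on $\Delta$ the cohomology of the complex
$\cM^\bullet(\Delta)$ lies in degree $0$ of the grading, and
$$
H^j(\cM^\bullet(\Delta))\simeq\widetilde H^{j-1}(\Delta).
$$
These isomorphisms commute with the restriction to smaller subcomplexes.
\end{lemma}
\begin{proof}
Regard the set of faces of $\Delta$ as a topological space whose nonempty open
sets are the subcomplexes. Our sheaves are sheaves on this space, with stalks
$\cM(F)$, and pure sheaves are flabby. So $\cM^\bullet$ is a flabby resolution of
the sheaf $\mathcal J$ with stalk $\R$ at $\varnothing$ and zero stalks
elsewhere.

The sheaf $\mathcal J$ is the kernel of the surjection from the constant sheaf on
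$\Delta$ to the constant sheaf on the closed subset
$\Delta\setminus\{\varnothing\}$. The first sheaf is flabby with sections $\R$,
since every nonempty open set contains $\varnothing$ and is connected. The
cohomology of the second is the cohomology of the order complex of
$\Delta\setminus\{\varnothing\}$, that is, of the barycentric subdivision of
$\Delta$. It remains to write the long exact sequence.
\end{proof}

\begin{prop}\label{res}
There is a resolution on $\partial P$ such that for all $F$ and $j$
\begin{equation}\label{bound}
\cM^j(F,\partial F)\ \text{ vanishes in degrees }<\frac{r(F)-j}{2}.
\end{equation}
\end{prop}

Note that a summand $\cL^G\langle m\rangle$ of $\cM^j$ contributes
$A_G\langle m\rangle$ to $\cM^j(G,\partial G)$. So (\ref{bound}) implies
\begin{equation}\label{shift}
m\geqslant\frac{r(G)-j}{2}\quad\text{for every summand }
\cL^G\langle m\rangle\text{ of }\cM^j.
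\end{equation}

\begin{proof}
We add the faces one at a time. On $\{\varnothing\}$ take $\cM^0=\R$ and
$\cM^j=0$ for $j\geqslant 1$. Suppose that the resolution is defined on a
subcomplex that contains $\partial F$ but not $F$, and let $r=r(F)\geqslant 1$.
Put $B^j=\cM^j(\partial F)$ and denote the differential of $B^\bullet$ by $D$.
We need an exact complex of free $A_F$-modules that starts with $\cL(F)$, maps
onto $B^\bullet$, and has a kernel satisfying (\ref{bound}).

{\itshape Step 1: free covers.} Write $\cM^j=\bigoplus\cL^G\langle m\rangle$ and
set $E^j=\bigoplus\cL^G(F)\langle m\rangle$, $E^{-1}=0$. Only faces
$G\subsetneq F$ contribute, and $E^0=\cL(F)$. The module $E^j$ is free, and we
have a surjection $\pi\colon E^j\to B^j$. Its kernel
$R^j=\bigoplus\cL^G(F,\partial F)\langle m\rangle$ is free. By (\ref{shift}) we
have $m+\frac{r-r(G)}{2}\geqslant\frac{r-j}{2}$, so
\begin{equation}\label{R}
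R^j\ \text{ vanishes in degrees }\leqslant\frac{r-j}{2}.
\end{equation}

{\itshape Step 2: an exact complex.} Put $T^j=E^j\oplus E^{j-1}$ with the
differential $(a,b)\mapsto(0,a)$. This complex is exact, and
$$
p\colon T^\bullet\to B^\bullet,\qquad p(a,b)=\pi a+D\pi b,
$$
is a surjective map of complexes. Let $N^\bullet=\Ker p$. Choose maps
$\widetilde D\colon E^{j-1}\to E^j$ with $\pi\widetilde D=D\pi$, and let
$U^j=\{(-\widetilde Db,b):b\in E^{j-1}\}$. Then $U^j$ is free, and
\begin{equation}\label{split}
T^j=E^j\oplus U^j,\qquad N^j=R^j\oplus U^j.
\end{equation}

{\itshape Step 3: the kernel.} The complex $\partial F$ is a sphere of dimension
$r-2$. By Lemma \ref{coh} the only cohomology of $B^\bullet$ is $H^{r-1}=\R$, in
degree $0$. So the only cohomology of $N^\bullet$ is $H^r=\R$.

A finite complex of graded free modules is the direct sum of a minimal complex
and of trivial complexes
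$A_F\langle m\rangle\xrightarrow{\ \simeq\ }A_F\langle m\rangle$. In our case the
minimal summand is a minimal free resolution of $\R$ ending in position $r$, that
is, the Koszul complex. Its term in position $j$ is generated in degree $r-j$ for
$0\leqslant j\leqslant r$, and is zero otherwise.

Call a trivial summand in positions $j,j+1$ {\itshape low} if $2m<r-j$. Let
$C^\bullet\subset N^\bullet$ be the sum of the low summands.

{\itshape Step 4: removing the low summands.} A low summand that starts in
position $j$ has $2m\leqslant r-j-1$, and one that ends in position $j$ has
$2m\leqslant r-j$. Thus $C^j$ is generated in degrees $\leqslant(r-j)/2$. By
(\ref{R}) and (\ref{split}) the modules $N^j$ and $U^j$ coincide in these
degrees, so $C^j\subset U^j$. Being a direct summand of $N^j$, the module $C^j$
is also a direct summand of $U^j$. Therefore
$$
\cM^j(F):=T^j/C^j\simeq E^j\oplus U^j/C^j
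$$
is free. The complex $\cM^\bullet(F)$ is exact, because $T^\bullet$ and
$C^\bullet$ are exact, and it maps onto $B^\bullet$. Since $U^0=0$, we have
$\cM^0(F)=\cL(F)$.

Finally, $\cM^j(F,\partial F)=N^j/C^j$. Its generators from the Koszul complex
have degree $r-j\geqslant(r-j)/2$. Those from the remaining trivial summands have
degree $\geqslant(r-j)/2$ if the summand starts in position $j$, and degree
$\geqslant(r-j+1)/2$ if it ends there. This proves (\ref{bound}).
\end{proof}

\begin{example}
For a simplicial polytope one can take $\cM^j=\bigoplus_{r(F)=j}\cL^F$. The
sections of $\cL^F$ form the face ring of the star of $F$, and we recover the
partition complex \cite{AY}. If $F$ is an $n$-gon, then $\cL(F)$ has $n-3$
generators of degree $1$, and $\cM^1$ acquires $n-3$ extra summands
$\cL^F\langle 1\rangle$. They are the sheaf counterpart of the diagonals that one
adds to a polygon in rigidity theory.
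\end{example}

\begin{rem}
Proposition \ref{res} is a form of the statement that the standard objects are
perverse in the category of Braden and Lunts \cite{BrL}. Complexes of this kind
are used in \cite{Br} to compare the $g$-numbers of a polytope and of its polar.
We have given a direct proof of the one inequality that we need.
\end{rem}

\section{Topological Lower Bound}
Fix a resolution $\cM^\bullet$ as in Proposition \ref{res}, and let
$1\leqslant k\leqslant d/2$.

\begin{lemma}\label{vanish}
For every subcomplex $\Delta$ and every $j\geqslant 1$ the restriction map
$$
\Tor_j(\cM^j(\St\Delta))_k\to\Tor_j(\cM^j(\Delta))_k
$$
is zero.
\end{lemma}
\begin{proof}
It is enough to consider one summand $\cL^F\langle m\rangle$ of $\cM^j$. Since
$\cM^j(\varnothing)=0$, the face $F$ is nonempty.

If $F\notin\Delta$, then $\cL^F(\Delta)=0$, and the target is zero.

If $F\in\Delta$, then every face $G\ne P$ containing $F$ belongs to $\St\Delta$.
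Hence $\cL^F(\St\Delta)=\cL^F(\partial P)$. For $j\geqslant 2$ the source is zero
by Corollary \ref{tor}. For $j=1$ the same corollary shows that $\Tor_1$ vanishes
in all degrees up to $m+(d+1-r(F))/2$. By (\ref{shift})
$$
m+\frac{d+1-r(F)}{2}\geqslant\frac{r(F)-1}{2}+\frac{d+1-r(F)}{2}=\frac d2
\geqslant k,
$$
so the source is zero again.
\end{proof}

\begin{thm}\label{main}
Let $P$ be a convex $d$-polytope and $1\leqslant k\leqslant d/2$. For every
subcomplex $\Delta\subset\partial P$
$$
g_k(P)\geqslant\binom{d+1}{k}\,b_k(\Delta).
$$
\end{thm}
\begin{proof}
For a subcomplex $\Gamma$ tensor $\cM^\bullet(\Gamma)$ with the Koszul resolution
of $\R$ over $A$, and take the part of degree $k$. We obtain a double complex
with terms
$$
\cM^j(\Gamma)_{k-i}\otimes\Lambda^iV^*,\qquad j\geqslant 0,\quad
0\leqslant i\leqslant k.
$$
Let $Y(\Gamma)$ be its total complex, with this term in position $j-i$.

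By Lemma \ref{coh} the projection of $\cM^\bullet(\Gamma)$ onto its part of
degree $0$ is a quasi-isomorphism of complexes of $A$-modules. It remains a
quasi-isomorphism after tensoring with a finite free complex. On the part of
degree $0$ linear functions act by zero, and only $i=k$ contributes. Therefore
\begin{equation}\label{H0}
H^0(Y(\Gamma))\simeq H^k(\cM^\bullet(\Gamma))\otimes\Lambda^kV^*\simeq
\widetilde H^{k-1}(\Gamma)\otimes\Lambda^kV^*,
\end{equation}
and these isomorphisms commute with restrictions.

Let $Y_a(\Gamma)\subset Y(\Gamma)$ be the subcomplex formed by the terms with
$j\geqslant a$. The quotient $Y_a/Y_{a+1}$ is the Koszul complex of
$\cM^a(\Gamma)$ in degree $k$, shifted by $a$ positions. So there are exact
sequences, natural in $\Gamma$,
\begin{equation}\label{seq}
H^0(Y_{a+1}(\Gamma))\to H^0(Y_a(\Gamma))\to\Tor_a(\cM^a(\Gamma))_k.
\end{equation}
Moreover $H^0(Y_{k+1}(\Gamma))=0$, since there are no terms with $j=i>k$.

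For $a=0$ and $\Gamma=\St^k\Delta$ the second arrow of (\ref{seq}) is a map
$$
w\colon H^0(Y(\St^k\Delta))\to\Tor_0(\cL(\St^k\Delta))_k.
$$
Let $z\in\Ker w$. We claim that for $0\leqslant a\leqslant k$ the restriction of
$z$ to $\St^{k-a}\Delta$ comes from $H^0(Y_{a+1}(\St^{k-a}\Delta))$. For $a=0$
this is (\ref{seq}). Suppose that $a<k$ and that the restriction comes from a
class $z'$ of this group. By Lemma \ref{vanish} the image of $z'$ in
$\Tor_{a+1}(\cM^{a+1}(\St^{k-a-1}\Delta))_k$ is zero. By (\ref{seq}) the
restriction of $z'$ comes from $H^0(Y_{a+2}(\St^{k-a-1}\Delta))$. This proves the
claim. For $a=k$ it says that $z$ restricts to zero on $\Delta$.

Thus the restriction $H^0(Y(\St^k\Delta))\to H^0(Y(\Delta))$ vanishes on
$\Ker w$, and its rank is at most $\rk w$. By (\ref{H0}) this rank equals
$\binom{d+1}{k}b_k(\Delta)$. By Corollary \ref{tor} we have
$\rk w\leqslant g_k(P)$.
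\end{proof}

The graph of a stacked polytope is chordal. The next statement is a substitute
for this fact for general polytopes. The width of the neighbourhood in it does
not depend on $d$.

\begin{cor}
If $g_k(P)<\binom{d+1}{k}$, in particular if $g_k(P)=0$, then every reduced
$(k-1)$-cycle of a subcomplex $\Delta\subset\partial P$ is a boundary in
$\St^k\Delta$.
\end{cor}

\section{Maps to the Sphere}
We give the unit sphere $S^{d-1}$ the angular metric, and denote by $B(c,\theta)$
the open cap with centre $c$ and radius $\theta$. As before,
$1\leqslant k\leqslant d/2$.

\begin{defin}
Let $\delta>0$. A {\itshape $\delta$-map} is a continuous map
$\varphi\colon\partial P\to S^{d-1}$ of nonzero degree such that the image of
every proper face has diameter at most $\delta$.
\end{defin}

\begin{prop}\label{maps}
Let $\rho=(k+2)\delta\leqslant\pi/2$. Suppose that there are $\delta$-maps
$\varphi_1,\dots,\varphi_n$ and points $c_1,\dots,c_n\in S^{d-1}$ such that the
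sets $\varphi_i^{-1}(B(c_i,2\rho))$ are pairwise disjoint. Then
$g_k(P)\geqslant n\binom{d+1}{k}$.
\end{prop}
\begin{proof}
Choose a $k$-dimensional subspace $E_i\perp c_i$ and consider the $(k-1)$-sphere
$$
S_i=\{c_i\cos\rho+u\sin\rho:\ u\in E_i,\ |u|=1\}.
$$
Let $O_i$ and $W_i$ be its open neighbourhoods of radii $\delta$ and $\rho$. Then
$W_i\subset B(c_i,2\rho)$. The distance from $S_i$ to $S^{d-1}\cap E_i^\perp$
equals $\rho$, so the orthogonal projection maps $W_i$ to $E_i\setminus\{0\}$.
Hence the class $[S_i]$ is nonzero in $\widetilde H_{k-1}(W_i)$.

The map $\varphi_i^{-1}(O_i)\to O_i$ is a proper map of oriented manifolds, and
it has degree $\deg\varphi_i\ne0$ over each component. By Poincar\'e duality and
the projection formula it is onto in real homology. So there is a reduced cycle
$z_i$ in $\varphi_i^{-1}(O_i)$ whose class is mapped to $[S_i]$.

Let $\Delta_i$ be the smallest subcomplex containing all proper faces that meet
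$\varphi_i^{-1}(O_i)$. It contains $z_i$, and its image lies at distance less
than $2\delta$ from $S_i$. Each application of $\St$ increases this distance by
at most $\delta$. Thus $\varphi_i(\St^k\Delta_i)\subset W_i$. It follows that
$z_i$ is nonzero in $\widetilde H_{k-1}(\St^k\Delta_i)$, and that the complexes
$\St^k\Delta_i$ have no common points. For $\Delta=\bigcup\Delta_i$ we have
$\St^k\Delta=\bigcup\St^k\Delta_i$, so $b_k(\Delta)\geqslant n$. Now apply
Theorem \ref{main}.
\end{proof}

\begin{cor}\label{onemap}
If $P$ has a $\delta$-map with $4(k+2)\delta\leqslant 1$, then
$$
g_k(P)\geqslant\binom{d+1}{k}\bigl(4(k+2)\delta\bigr)^{-(d-1)}.
$$
\end{cor}
\begin{proof}
Let $c_1,\dots,c_n$ be a maximal set of points with pairwise distances at least
$4\rho$. The caps $B(c_i,2\rho)$ are disjoint, and the caps $B(c_i,4\rho)$ cover
the sphere. A cap of radius $\theta\leqslant\pi/2$ has normalized measure at most
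$\sin^{d-1}\theta\leqslant\theta^{d-1}$. So $n\geqslant(4\rho)^{-(d-1)}$. Apply
Proposition \ref{maps} with all $\varphi_i$ equal to the given map.
\end{proof}

\begin{thm}
Let $\mathbb B$ be the unit ball and let
$\mathbb B\subset P\subset(1+\eps)\mathbb B$, where
$12(k+2)\sqrt\eps\leqslant1$. Then
$$
g_k(P)\geqslant\binom{d+1}{k}\bigl(12(k+2)\sqrt\eps\,\bigr)^{-(d-1)}.
$$
\end{thm}
\begin{proof}
The radial projection of a facet lies in a closed cap of radius $\theta$, where
$1+\eps=1/\cos\theta\geqslant1+\theta^2/2$. So
$2\theta\leqslant 2\sqrt{2\eps}\leqslant3\sqrt\eps$, and the radial projection is
a $3\sqrt\eps$-map.
\end{proof}

\section{Approximation of Convex Bodies}
Let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty
interior.

\begin{defin}
A point $x\in\partial K$ is {\itshape elliptic} if there are orthonormal
coordinates $(y,t)\in\R^{d-1}\times\R$ with origin $x$ such that
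$K\subset\{t\geqslant0\}$ and near $x$ the boundary is a graph
$t=q(y)+o(|y|^2)$, where $q$ is a positive definite quadratic form.

For $\lambda>8$ and a positive integer $n$ let $X(\lambda,n)$ be the set of
elliptic points at which $|y|^2/n\leqslant q(y)\leqslant n|y|^2$ for all $y$, and
$$
|t-q(y)|\leqslant\lambda^{-2}q(y)\quad\text{for all }(y,t)\in\partial K
\text{ with }|(y,t)|\leqslant1/n.
$$
\end{defin}

For each $\lambda$ the sets $X(\lambda,n)$, $n\geqslant 1$, cover all elliptic
points. The body has positive affine surface area exactly when its elliptic
points have positive measure (see \cite{Sch}). This is so for every body of class
$C^2$: all boundary points near a point of contact with a circumscribed ball are
elliptic.

\begin{lemma}\label{local}
For $\lambda>8$ and $n\geqslant1$ there is $\eps_0>0$ with the following
property. If $\dist(P,K)\leqslant\eps<\eps_0$ and $x\in X(\lambda,n)$, then $P$
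has an $(8\pi/\lambda)$-map that sends all points at distance more than
$2\lambda\sqrt{n\eps}$ from $x$ to the south pole.
\end{lemma}
\begin{proof}
Below $\eps$ is small in terms of $\lambda$ and $n$. We use the coordinates at
$x$ and the Euclidean norm $\|y\|=\sqrt{q(y)}$. Consider the cylinders
$$
\Omega_a=\Bigl\{(y,t):\ \|y\|\leqslant a\lambda\sqrt\eps,\
|t|\leqslant\frac1{2n}\Bigr\},\qquad a=1,2.
$$
Since $P$ and $K$ are convex, every point $(y,t)\in\partial P$ lies within $\eps$
of a point $(y',t')\in\partial K$. If $(y,t)\in\Omega_2$, then
$|(y',t')|\leqslant1/n$ and $|q(y)-q(y')|=O(\eps^{3/2})\leqslant\eps$. So
$|t'-q(y')|\leqslant\lambda^{-2}q(y')\leqslant5\eps$, and we obtain
\begin{equation}\label{graph}
|t-q(y)|\leqslant7\eps\quad\text{on }\partial P\cap\Omega_2.
\end{equation}

The convex set $\{t>(1+\lambda^{-2})q(y),\ |(y,t)|<1/n\}$ contains no point of
$\partial K$. It meets the interior of $K$, because $K$ contains a
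full-dimensional truncated cone with apex $x$. So it lies in $K$. Hence the
$2\eps$-neighbourhood of the top of $\Omega_2$ lies in $K$, and the top itself
lies in the interior of $P$. The bottom of $\Omega_2$ lies outside $P$. Therefore
each vertical segment of $\Omega_2$ meets $\partial P$ exactly once, and
$\partial P\cap\Omega_2$ is the graph of a continuous function of $y$.

Take a segment in $\partial P\cap\Omega_2$ with endpoints over $y_1$ and $y_2$.
Applying (\ref{graph}) to the endpoints and to the midpoint, we get
$$
\frac{\|y_1-y_2\|^2}{4}=\frac{q(y_1)+q(y_2)}2-q\Bigl(\frac{y_1+y_2}2\Bigr)
\leqslant14\eps.
$$
So $\|y_1-y_2\|<8\sqrt\eps<\lambda\sqrt\eps$. Thus a proper face that meets
$\Omega_1$ cannot reach the boundary of $\Omega_2$, and its projection has
diameter at most $8\sqrt\eps$ in the norm $\|\cdot\|$.

Identify $(\R^{d-1},\|\cdot\|)$ with the tangent space of $S^{d-1}$ at the north
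pole. On $\partial P\cap\Omega_1$ put
$\varphi(y,t)=\exp\bigl(\pi y/(\lambda\sqrt\eps)\bigr)$, and send the rest of
$\partial P$ to the south pole. This map is continuous and has degree $\pm1$.
The exponential map of the sphere does not increase distances, so the image of
each proper face has diameter at most $8\pi/\lambda$. By (\ref{graph}) the set
$\partial P\cap\Omega_1$ lies within $2\lambda\sqrt{n\eps}$ of $x$.
\end{proof}

\begin{thm}\label{limit}
Suppose that $K$ has a boundary of class $C^1$, or is strictly convex, or has an
elliptic point. If convex polytopes $P_i$ converge to $K$, then
$$
\lim_{i\to\infty}g_k(P_i)=\infty\qquad\text{for all }1\leqslant k\leqslant d/2.
$$
\end{thm}
\begin{proof}
By Corollary \ref{onemap} it is enough to show that for every $\delta>0$ all but
finitely many $P_i$ have a $\delta$-map. If $K$ has an elliptic point, this is
Lemma \ref{local} with $\lambda$ large.

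In the other two cases put the origin inside $K$. There is a continuous map
$\gamma\colon\partial K\to S^{d-1}$ of degree $\pm1$ that is constant on every
segment in $\partial K$. For a strictly convex body take the radial projection.
For a body of class $C^1$ take the Gauss map. It is homotopic to the radial
projection, and it is constant on a segment in $\partial K$, because the
supporting hyperplane at the midpoint contains the whole segment.

Let $\varphi_i$ be the radial projection $\partial P_i\to\partial K$ followed by
$\gamma$. Suppose that infinitely many $\varphi_i$ are not $\delta$-maps. Then
there are segments $[u_i,v_i]\subset\partial P_i$ such that $\varphi_i(u_i)$ and
$\varphi_i(v_i)$ are more than $\delta$ apart. A subsequence converges to a
segment $[u,v]\subset\partial K$ with $\gamma(u)\ne\gamma(v)$, which is a
contradiction.
\end{proof}

\begin{thm}\label{rate}
Let $1\leqslant k\leqslant d/2$, and let $G_k(K,\eps)$ be the minimum of $g_k(P)$
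over all convex $d$-polytopes with $\dist(P,K)\leqslant\eps$.
\begin{enumerate}
\item If $K$ has positive affine surface area, then there is $c>0$ such that
$G_k(K,\eps)\geqslant c\,\eps^{-(d-1)/2}$ for all small $\eps$.
\item If $\partial K$ is of class $C^2$ with everywhere positive curvature, then
also $G_k(K,\eps)\leqslant C\,\eps^{-(d-1)/2}$ for some $C$ and all small $\eps$.
\end{enumerate}
\end{thm}
\begin{proof}
1. Let $\lambda=16(k+2)$ and $\delta=8\pi/\lambda$, so that
$\rho=(k+2)\delta=\pi/2$. Choose $n$ such that $X=X(\lambda,n)$ has positive
outer measure. Let $x_1,\dots,x_N$ be a maximal subset of $X$ with pairwise
distances at least $s=5\lambda\sqrt{n\eps}$. The balls of radius $s$ around these
points cover $X$. By convexity the area of $\partial K$ in such a ball is at most
the area of a sphere of radius $s$. Hence $N\geqslant c\,\eps^{-(d-1)/2}$, where
$c>0$ does not depend on $\eps$.

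Let $\dist(P,K)\leqslant\eps$. Lemma \ref{local} gives a $\delta$-map $\varphi_i$
for each $x_i$. The open cap of radius $2\rho=\pi$ around the north pole omits
the south pole, so its preimages under the maps $\varphi_i$ are disjoint. By
Proposition \ref{maps} we have $g_k(P)\geqslant N$.

2. This is the standard net construction. There are $0<r<R$ such that at every
boundary point $K$ contains a tangent ball of radius $r$ and lies in a tangent
ball of radius $R$ \cite{Sch}. Let $Z\subset\partial K$ be a maximal set with
pairwise distances at least $\sqrt{2r\eps}$, and let $P$ be its convex hull.

Fix a direction, and let $x\in\partial K$ be the point with this outer normal.
Some point of $Z$ lies within $\sqrt{2r\eps}$ of $x$. It is not interior to the
inner ball at $x$, so it lies at depth at most $\eps$ under the tangent
hyperplane. Therefore $\dist(P,K)\leqslant\eps$. Using the outer ball, we see
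that the face of $P$ in the chosen direction lies within $\sqrt{2R\eps}$ of $x$.

So all proper faces through a given vertex use a bounded number of points of $Z$.
Hence all flag numbers of $P$ are $O(|Z|)=O(\eps^{-(d-1)/2})$, and so is
$g_k(P)$.
\end{proof}

\section{Problem of the Description of Toric $g$-Vectors}
Theorem \ref{main} relates the flag vector to the way in which the faces are
arranged. It does not characterize the flag vectors of polytopes, and the
question raised in \cite{BE} remains open.

For simplicial polytopes the $g$-theorem \cite{St1,BiL} has two groups of
inequalities, $g_k\geqslant0$ and $g_{k+1}\leqslant g_k^{\langle k\rangle}$.
Theorems \ref{limit} and \ref{rate} show that for arbitrary polytopes near a
smooth body the first group is far from being tight. We prove nothing about the
second group. Even its validity for all polytopes is a conjecture of Stanley
\cite{St2}. So the following analogue of the result of \cite{H} is open.

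\begin{quest}
Let arbitrary convex polytopes $P_i$ converge to a smooth body, and let
$1\leqslant k\leqslant d/2-1$. Denote by $m_i$ the least integer $m\geqslant 0$
with $m^{\langle k\rangle}\geqslant g_{k+1}(P_i)$. Does $g_k(P_i)-m_i$ tend to
infinity?
\end{quest}

\end{document}
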